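\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=2.1cm,top=2.25cm,right=2.1cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}{\mathrm{b}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Tan}{Tan}

\title{Capacity density and rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

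\begin{document}

\begin{abstract}
We prove density theorems of Besicovitch--Marstrand--Mattila type for the variational
$p$-capacity and for the fractional capacities defined by Gagliardo seminorms. An Ahlfors
regular set of positive capacity is rectifiable if and only if its lower centered and upper
uncentered capacity densities agree almost everywhere. A Carleson version of this condition
characterizes uniform rectifiability. Existence of the centered density alone forces the
dimension to be an integer, and it gives rectifiability when assumed for a sequence of orders
tending to the critical one. The results hold in every codimension, and they appear to be new
even for the Newtonian capacity.
\end{abstract}
\maketitle

\section{Introduction}

This paper connects the capacity density conditions of \cite{Lewis,IMV} with the density
theorems of geometric measure theory. Let $n\ge2$, $0<\beta\le1$ and $1<p<n/\beta$, and write
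$\alpha=n-\beta p$. We consider the energies
\[
\En(u)=\int_{\R^n}\int_{\R^n}\frac{|u(x)-u(y)|^p}{|x-y|^{n+\beta p}}\,dy\,dx\quad(\beta<1),
\qquad
\En(u)=\int_{\R^n}|\nabla u|^p\,dx\quad(\beta=1).
\]
The capacity $\cp(K)=\cp_{\beta,p}(K)$ of a compact set $K\subset\R^n$ is the infimum of
$\En(u)$ over compactly supported Lipschitz functions with $u\ge1$ on $K$. For $p=2$ it is a
multiple of the Riesz or Newtonian capacity. For a closed set $E$ and a closed ball $B(x,r)$,
let
\[
\theta_E(x,r)=r^{-\alpha}\cp(E\cap B(x,r)).
\]
A closed set $E$ with at least two points satisfies the \emph{capacity density condition} if,
for some $c_0>0$,
\begin{equation}\label{e.cdc}
\theta_E(x,r)\ge c_0\qquad\text{for all }x\in E\text{ and }0<r<\diam(E).
\end{equation}
For $\beta=1$, this condition is equivalent to a pointwise Hardy inequality \cite{KLT}, and it
is self-improving by a theorem of Lewis \cite{Lewis}. Ihnatsyeva, Mohanta and V\"ah\"akangas
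\cite{IMV} established both facts for $\beta<1$, and showed that \eqref{e.cdc} amounts to a
density condition for a Hausdorff content of dimension larger than $\alpha$. A lower bound for
$\theta_E$ therefore detects only the size of $E$, and it does not distinguish a plane from a
Cantor set of the same dimension. We ask what the \emph{value} of the capacity density says
about $E$.

For Hausdorff measure the corresponding question has a classical answer. A set of finite
$\Ha^d$ measure has density one almost everywhere exactly when it is rectifiable, by the
theorems of Besicovitch \cite{Bes}, Marstrand \cite{Mar61} and Mattila \cite{Mat75}. Marstrand
\cite{Mar64} showed that the existence of the density forces $d$ to be an integer, and Preiss
\cite{Preiss} showed that it implies rectifiability. The quantitative counterpart is due to
David--Semmes \cite{DS} and Tolsa \cite{Tolsa}.

Our main contribution is a theory of this kind for capacities. We say that the \emph{capacity
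density exists} at $x\in E$ if $\lim_{r\to0}\theta_E(x,r)$ exists. It \emph{exists strongly} if
\begin{equation}\label{e.strong}
\liminf_{r\to0}\theta_E(x,r)=\limsup_{r\to0}\,\sup_{y\in B(x,r)}\theta_E(y,r).
\end{equation}
Condition \eqref{e.strong} plays the role of density one, since the upper density of Hausdorff
measure over uncentered balls is at most one almost everywhere. We denote by $\theta_k$ the
capacity of a $k$-dimensional unit disc. Recall that a closed set $E$ is Ahlfors $d$-regular if
$C_E^{-1}r^d\le\Ha^d(E\cap B(x,r))\le C_Er^d$ for $x\in E$ and $0<r<\diam(E)$. Such a set
satisfies \eqref{e.cdc} if $d>\alpha$, and has zero capacity otherwise.

\begin{theorem}\label{t.main}
Let $E\subset\R^n$ be Ahlfors $d$-regular, where $d>\alpha$ is a real number. Then the following
conditions are equivalent:
\begin{itemize}
\item[(i)] $d$ is an integer and $E$ is $d$-rectifiable.
\item[(ii)] The $(\beta,p)$-capacity density exists strongly at $\Ha^d$-almost every $x\in E$.
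\item[(iii)] For some sequence $\gamma_j\le\beta$ decreasing strictly to $(n-d)/p$, each
$(\gamma_j,p)$-capacity density exists at $\Ha^d$-almost every $x\in E$.
\end{itemize}
Moreover, if the $(\beta,p)$-capacity density merely exists $\Ha^d$-almost everywhere, then $d$
is an integer and the density equals $\theta_d$ almost everywhere. If in addition $d=1$ or
$n=2$, then {\rm(i)} holds.
\end{theorem}

We do not know whether the last implication remains true for $2\le d\le n-1$. Thus the exact
analogue of Preiss' theorem, with the centered density of a single capacity, is left open in
that range.

Theorem \ref{t.main} rests on the following result, which needs no measure on $E$. Tangents and
$\sigma$-porous sets are defined in Sections \ref{s.prelim} and \ref{s.density}. A
$\sigma$-porous subset of $E$ is null for every doubling measure with support $E$.

\begin{theorem}\label{t.tangents}
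Let $E\subset\R^n$ satisfy \eqref{e.cdc}. Then the following statements hold for all $x$ outside
a $\sigma$-porous subset of $E$.
\begin{itemize}
\item[(a)] If the capacity density exists at $x$, then it equals $\theta_k$ for an integer
$\alpha<k\le n$, and some tangent of $E$ at $x$ is a $k$-plane.
\item[(b)] The capacity density exists strongly at $x$ if and only if there is an integer $k$
such that every tangent of $E$ at $x$ is a $k$-plane.
\end{itemize}
\end{theorem}

Our third main result is Theorem \ref{t.ur}. It states that an Ahlfors regular set is uniformly
rectifiable if and only if an approximate form of \eqref{e.strong} holds outside a Carleson set
of locations and scales.

The proofs for measures depend on additivity, through moment identities or reflection
arguments. Capacities are far from additive, and their homogeneity $\alpha$ is not the
dimension of the set. Our strategy is as follows. A blow-up leads to sets $F$ of constant
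capacity density. Strong subadditivity and the Hahn--Banach theorem attach to each $x\in F$ a
measure which is dominated by the capacity and agrees with it on balls centered at $x$. Under
\eqref{e.strong}, the barycenter of this measure is $x$. The coordinate functions on $F$ then
have a mean value property, although the measure changes with the point and is not explicit.
The main step is a lower bound for these measures, of the optimal order, when $F$ lies in a thin
slab. It shows that the measures of different points overlap, and this makes flatness
self-improving.

The outline is as follows. Section \ref{s.prelim} contains preliminaries. In Section
\ref{s.incr} we estimate how much the capacity grows when a set is enlarged, and Section
\ref{s.uniform} treats sets of constant capacity density. The self-improvement of flatness is
proved in Section \ref{s.flat}. In Section \ref{s.critical} we show that capacities of almost
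critical order are almost additive; the implication from (iii) to (i) is thereby reduced to a
theorem of Preiss. The main results are proved in Sections \ref{s.density} and \ref{s.ur}.

We close with some remarks on earlier work. Capacity and measure densities were compared by
Martio \cite{Martio}, and a dichotomy for the capacity density at large scales is studied in
\cite{ABBS}. Closest to our results are the sufficient condition for uniform rectifiability in
terms of Hausdorff content by Azzam and Hyde \cite{AzH}, and the characterizations by
regularized distances and Green functions in \cite{DEM,DM}. We borrow several ideas. The use of
a touching point and a barycenter is Marstrand's \cite{Mar64}, and vanishing barycenters appear
in Mattila's symmetric measures \cite{Mat95}. The scheme of oscillation decay, compactness and a
harmonic limit follows Savin \cite{Savin}. The passage from rigidity at infinity to
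rectifiability is Preiss' \cite{Preiss}, and its Carleson version is modeled on \cite{Tolsa}.

\section{Preliminaries}\label{s.prelim}

Closed and open balls are denoted by $B(x,r)$ and $U(x,r)$. The letters $C$ and $c$ stand for
positive constants that depend only on $n$, $\beta$ and $p$, unless indicated otherwise. We
write $Du=u(x)-u(y)$ if $\beta<1$ and $Du=\nabla u$ if $\beta=1$. By $\En(u;B)$ we mean the
energy with integration restricted to $B\times B$ or to $B$, respectively.

We use the following standard facts, see \cite{AH,HKM,Mazya}. The capacity is monotone,
invariant under isometries and homogeneous of degree $\alpha$. If $K_\eta$ is the closed
$\eta$-neighborhood of a compact set $K$, then $\cp(K_\eta)\to\cp(K)$ as $\eta\to0$. We have
$\theta_k>0$ if and only if $k>\alpha$. Since
$\En(\max\{u,v\})+\En(\min\{u,v\})\le\En(u)+\En(v)$, the capacity is strongly subadditive:
\begin{equation}\label{e.ssa}
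\cp(K\cup K')+\cp(K\cap K')\le\cp(K)+\cp(K').
\end{equation}
Moreover, $\cp(K)$ is the minimum of $\En(u)$ over the quasicontinuous functions in the
homogeneous Sobolev space $\dot W^{\beta,p}$ with $u\ge1$ quasieverywhere on $K$. The minimizer,
called the capacitary potential, is unique. It satisfies $0\le u\le1$ and solves the
(fractional) $p$-Laplace equation outside $K$.

If $0\le\chi\le1$ is $\delta^{-1}$-Lipschitz, then the product rule gives
\begin{equation}\label{e.product}
\En(\chi w)^{1/p}\le\En(w)^{1/p}+C\delta^{-\beta}\|w\|_{L^p(\spt\chi)}.
\end{equation}
We also need Maz$'$ya's inequality, see \cite{Mazya} and \cite[Lemma 3.8]{IMV}. If a Lipschitz
function $w$ vanishes on $E\cap B(x,\delta)$, then
\begin{equation}\label{e.mazya}
\theta_E(x,\delta)\int_{B(x,4\delta)}|w|^p\,dy\le C\delta^{\beta p}\,\En(w;B(x,4\delta)).
\end{equation}

For nonempty closed sets, $E_j\to F$ means that $\dist(\cdot,E_j)\to\dist(\cdot,F)$ locally
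uniformly. The closed sets containing the origin form a compact metrizable space
$\mathcal X$. We write $E_{x,r}=(E-x)/r$. The limits of $E_{x,r_j}$ with $r_j\to0$ are the
\emph{tangents} of $E$ at $x\in E$, and they form the family $\Tan(E,x)$. We call
$\T\subset\mathcal X$ \emph{invariant} if it is nonempty and closed, and $F_{y,r}\in\T$ whenever
$F\in\T$, $y\in F$ and $r>0$. Flatness is measured by
\[
\fl^k_E(x,r)=\frac1r\inf_P\max\Bigl\{\sup_{z\in E\cap U(x,r)}\dist(z,P),\
\sup_{z\in P\cap U(x,r)}\dist(z,E)\Bigr\},
\]
where $P$ runs over the $k$-planes through $x\in E$. This quantity is lower semicontinuous under
convergence of sets, and $r\,\fl_E^k(x,r)$ is nondecreasing in $r$.

The capacity density condition enters through the next lemma. See \cite{KK} for related
continuity results for Riesz capacities.

\begin{lemma}\label{l.cont}
Assume that $E_j\to F$ and that $\theta_{E_j}(x,r)\ge c_0>0$ for all $j$, $x\in E_j$ and
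$0<r<1$. Then, for $y\in\R^n$, $0<s<r$ and compact $K$,
\[
\cp(F\cap B(y,s))\le\liminf_{j\to\infty}\cp(E_j\cap B(y,r)),\qquad
\limsup_{j\to\infty}\cp(E_j\cap K)\le\cp(F\cap K).
\]
\end{lemma}

\begin{proof}
The second inequality holds since $E_j\cap K$ eventually lies in any neighborhood of $F\cap K$.

For the first one, pass to a subsequence along which the lower limit is a limit $L$. Let
$K=F\cap B(y,s)$, and choose $0<\delta_j\to0$ with $\dist(z,E_j)\le\delta_j$ for all $z\in K$.
Take test functions $0\le u_j\le1$ for $E_j\cap B(y,r)$ with $\En(u_j)\to L$, and set
\[
\chi_j=(1-\dist(\cdot,K)/\delta_j)_+,\qquad\varphi_j=\chi_j(1-u_j).
\]
We cover $\spt\chi_j$ by balls $B(x_i,4\delta_j)$ of bounded overlap, with
$x_i\in E_j\cap B(y,s+\delta_j)$. For large $j$, inequality \eqref{e.mazya} gives
$\int_{\spt\chi_j}(1-u_j)^p\le Cc_0^{-1}\delta_j^{\beta p}\En(u_j)$. By \eqref{e.product}, the
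functions $\varphi_j$ are bounded in the reflexive space $W^{\beta,p}(\R^n)$, and they tend to
zero in $L^p$. Hence they tend to zero weakly. By Mazur's lemma, there are convex combinations
$\sum t_j\varphi_j$, with arbitrarily large indices, of arbitrarily small energy. Since
$\sum t_j(u_j+\varphi_j)=1$ on $K$, the triangle inequality gives $\cp(K)\le L$.
\end{proof}

If $P$ is a $k$-plane, then
\begin{equation}\label{e.plane}
\theta_P(y,r)=\theta_k\bigl(1-\dist(y,P)^2/r^2\bigr)_+^{\alpha/2}.
\end{equation}
This function is continuous. Hence $\theta_{E_j}\to\theta_P$ locally uniformly in
$\R^n\times(0,\infty)$ when $F=P$ in Lemma~\ref{l.cont}.

\section{Increments of capacity}\label{s.incr}

For compact sets $A$ and $G$ we write
\[
\Delta(G\mid A)=\cp(A\cup G)-\cp(A).
\]
By \eqref{e.ssa}, this increment is nondecreasing and subadditive in $G$, and nonincreasing in
$A$. The following lemma shows that a set which carries a fixed part of the capacity of a ball
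also carries a fixed part of its increment, however small that increment is.

\begin{lemma}\label{l.key}
Let $A$ and $G$ be compact sets with $G\subset B(z,\rho)$ and $A\cap U(z,6\rho)=\emptyset$. Then
\[
\cp(G)\,\Delta(B(z,2\rho)\mid A)\le C\rho^\alpha\,\Delta(G\mid A).
\]
\end{lemma}

\begin{proof}
We may assume that $z=0$ and $\rho=1$, and we write $B_t=B(0,t)$. Let $u$ be the capacitary
potential of $A\cup G$ and let $v=1-u$. Then $v\ge0$ in $\R^n$, and $v$ is a solution in
$\{1<|x|<6\}$. Let $m$ and $M$ be the minimum and the maximum of $v$ on $\{2\le|x|\le4\}$.
Harnack's inequality gives $M\le Cm$. If $\beta<1$, we also have the tail estimate
\begin{equation}\label{e.tail}
\int_{\R^n\setminus B_4}v(y)^{p-1}|y|^{-n-\beta p}\,dy\le Cm^{p-1}.
\end{equation}
For these facts see \cite[Chapter 6]{HKM} if $\beta=1$, and \cite[Theorem 1.1 and Section 4]{DKP}
or \cite{Cozzi} if $\beta<1$. We claim that
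\begin{equation}\label{e.two}
\Delta(G\mid A)\ge c\,m^p\cp(G)\qquad\text{and}\qquad\Delta(B_2\mid A\cup G)\le Cm^p.
\end{equation}
The lemma follows from these, because $\Delta(B_2\mid A)=\Delta(G\mid A)+\Delta(B_2\mid A\cup G)$
and $\cp(G)\le C$.

For the first inequality we may assume that $m>0$. Let $t=\eta m$, where $0<\eta<1/2$ is chosen
below, and let $\varphi=(t-v)_+\mathbf 1_{B_2}$. In $B_4$ we have $\varphi=(t-v)_+$ and
$v+\varphi=\max\{v,t\}$. The function $1-v-\varphi$ is admissible for $A$, and $\varphi/t$ is
admissible for $G$. It therefore suffices to show that
\begin{equation}\label{e.gain}
\En(v)-\En(v+\varphi)\ge c\,\En(\varphi).
\end{equation}
If $\beta=1$, this is an identity with $c=1$. Let $\beta<1$. On $B_4\times B_4$ we have
$|Dv|=|D(v+\varphi)|+|D\varphi|$. Moreover, $|D(v+\varphi)|\ge m/2$ if $\varphi(x)>0$ and
$y\in B_4\setminus B_3$. Since $(a+b)^p-a^p\ge\frac12(b^p+a^{p-1}b)$ for $a,b\ge0$, we get
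\[
\En(v;B_4)-\En(v+\varphi;B_4)\ge\tfrac12\En(\varphi;B_4)+c\,m^{p-1}\int\varphi\,dx.
\]
If $x\in B_2$ and $y\notin B_4$, then adding $\varphi$ increases $|Dv|^p$ by at most
$pt^{p-1}\varphi(x)$, because $v(y)\ge0$. These pairs contribute at most $Ct^{p-1}\int\varphi$,
which is absorbed when $\eta$ is small. Finally, $\En(\varphi)\le C\En(\varphi;B_4)$ since
$\varphi$ is supported in $B_2$. This proves \eqref{e.gain}.

For the second inequality, let $\psi(x)=\min\{1,(|x|-2)_+\}$. Define $w=\min\{v,M\psi\}$ in
$B_4$ and $w=v$ elsewhere. Then $w=v$ outside $B_3$, and $1-w$ is admissible for $A\cup B_2$. We
have to show that $\En(w)-\En(v)\le Cm^p$. Within $B_4$ we have
$|Dw|^p\le|Dv|^p+M^p|D\psi|^p$, which settles the case $\beta=1$.

Let $\beta<1$. For $x\in B_2$ and $y\in B_4\setminus B_3$ we use instead that $|Dw|\le M$ and
$|Dv|^p\ge2^{1-p}v(x)^p-M^p$. Thus
\[
\En(w;B_4)-\En(v;B_4)\le Cm^p-c\int_{B_2}v^p\,dx.
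\]
If $x\in B_3$ and $y\notin B_4$, then $|Dw|^p-|Dv|^p\le p\,v(y)^{p-1}v(x)$. By \eqref{e.tail},
these pairs contribute at most
\[
Cm^{p-1}\int_{B_3}v\,dx\le Cm^p+Cm^{p-1}\int_{B_2}v\,dx.
\]
Young's inequality completes the proof of \eqref{e.two}.
\end{proof}

Suppose that a curve of length $\ell$ joins $z$ to $z_1$ and stays at distance at least $6\rho$
from $A$. We apply Lemma \ref{l.key} to a chain of balls of radius $\rho$ along the curve, with
consecutive centers at most $\rho$ apart. This gives
\begin{equation}\label{e.chain}
\Delta(B(z_1,\rho)\mid A)\le C^{1+\ell/\rho}\,\Delta(B(z,\rho)\mid A).
\end{equation}

\begin{lemma}\label{l.escape}
Let $z\ne x$ and $\rho>0$, and let $A\subset B(x,|z-x|+\rho)\setminus U(z,20\rho)$ be compact.
If $\nu$ is a unit vector with $\nu\cdot(z-x)\ge|z-x|/2$, then the ray $\{z+t\nu:t\ge0\}$ stays
at distance at least $6\rho$ from $A$. Moreover, $\Delta(B(z,\rho)\mid A)>0$.
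\end{lemma}

\begin{proof}
We have $\dist(z+t\nu,A)\ge\max\{20\rho-t,\,t/2-\rho\}\ge6\rho$. Suppose that
$\Delta(B(z,\rho)\mid A)=0$. By \eqref{e.chain}, the same then holds for all balls of radius
$\rho$ centered outside $B(x,|z-x|+7\rho)$. By subadditivity, $\cp(K)\le\cp(A)$ for every compact
$K$ outside this ball. This fails when $K$ is a large ball.
\end{proof}

When $1\le k<n$ is fixed, we write $z=(z',z'')\in\R^k\times\R^{n-k}$ and identify $\R^k$ with
$\R^k\times\{0\}$. The next lemma gives the increment at the rim of a thick disc, without any
asymptotics for its potential.

\begin{lemma}\label{l.slab}
Let $\alpha<k<n$. There is $0<\eps_0\le1/16$ with the following property. Let
$0<\eps\le\eps_0$ and $A_s=\{z:|z'|\le s,\ |z''|\le\eps\}$. Then, for $0<s\le1$ and every unit
vector $\nu\in\R^k$,
\[
\Delta\bigl(B((s+12\eps)\nu,4\eps)\mid A_s\bigr)\ge c\,\eps^k.
\]
\end{lemma}

\begin{proof}
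Denote the left-hand side by $m(s)$, for any $s>0$. By symmetry it does not depend on $\nu$. The
translates $A_s-s\nu$ increase with $s$, and hence $m$ is nonincreasing.

Let $1\le s\le4$. The ring $A_{s+13\eps}\setminus A_{s+12\eps}$ is covered by at most
$C\eps^{1-k}$ balls of the form $B((s+12\eps)\nu,4\eps)$. Since $A_s\subset A_{s+12\eps}$, we
obtain
\[
\cp(A_{s+13\eps})-\cp(A_{s+12\eps})\le C\eps^{1-k}m(s)\le C\eps^{1-k}m(1).
\]
Adding at most $2/\eps$ of these inequalities gives $\cp(A_3)-\cp(A_2)\le C\eps^{-k}m(1)$. As
$\eps\to0$, the left-hand side tends to $(3^\alpha-2^\alpha)\theta_k>0$.
\end{proof}

\section{Sets of constant capacity density}\label{s.uniform}

\begin{definition}
Let $a>0$. A nonempty closed set $F$ belongs to $\U(a)$ if $\theta_F(x,r)=a$ for all $x\in F$
and $r>0$. It belongs to $\U^*(a)$ if, in addition, $\theta_F(y,r)\le a$ for all $y\in\R^n$ and
$r>0$. For $F\in\U(a)$ and $x\in F$, a Radon measure $\sigma$ is \emph{tight} for $(F,x)$ if
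\[
\sigma(K)\le\cp(F\cap K)\ \text{ for all compact }K,\qquad
\sigma(B(x,r))=ar^\alpha\ \text{ for all }r>0.
\]
\end{definition}

Both classes are preserved by similarities and, by Lemma \ref{l.cont}, by limits. By
\eqref{e.plane}, every $k$-plane with $k>\alpha$ belongs to $\U^*(\theta_k)$.

\begin{lemma}\label{l.tight}
Let $F\in\U(a)$ and $x\in F$. Then there is a tight measure for $(F,x)$. If $F_j\in\U(a)$,
$F_j\to F$, $x_j\to x$, and $\sigma_j$ is tight for $(F_j,x_j)$, then a subsequence of
$\sigma_j$ converges weakly to a tight measure for $(F,x)$.
\end{lemma}

\begin{proof}
We begin with the second claim. The measures $\sigma_j$ are locally uniformly bounded, and any
weak limit $\sigma$ satisfies $\sigma(B(x,r))=ar^\alpha$. By Lemma \ref{l.cont},
$\sigma(K)\le\limsup_j\sigma_j(K_\eta)\le\cp(F\cap K_\eta)$ for all $\eta>0$. Hence $\sigma$ is
tight.

For the first claim, consider the Choquet integral
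\[
I(\varphi)=\int_0^\infty\cp(F\cap\{\varphi\ge t\})\,dt,\qquad\varphi\in C_c(\R^n).
\]
It is sublinear by \eqref{e.ssa} and Choquet's theorem \cite[\S54]{Choquet}. Let
$\varphi_R=(R-|\cdot-x|)_+$. The Hahn--Banach theorem gives a linear functional which is
dominated by $I$ and agrees with $I$ at $\varphi_R$. It is positive, because $I(\varphi)=0$ for
$\varphi\le0$. Thus it is given by a Radon measure $\sigma_R$, and $\sigma_R(K)\le\cp(F\cap K)$
for compact $K$. The equality at $\varphi_R$ reads
\[
\int_0^R\sigma_R(B(x,r))\,dr=\int_0^Rar^\alpha\,dr,
\]
and so $\sigma_R(B(x,r))=ar^\alpha$ for $r<R$. We let $R\to\infty$ and argue as above.
\end{proof}

Tight measures are bounded from below by increments. Let $\sigma$ be tight for $(F,x)$, let
$z\in F\setminus\{x\}$ and $\rho>0$, and set
\[
K=F\cap B(x,|z-x|+\rho),\qquad A=K\setminus U(z,20\rho).
\]
Then $\sigma(K)=\cp(K)$, $\sigma(A)\le\cp(A)$ and $F\cap B(z,\rho)\subset K$. Lemmas \ref{l.key}
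and \ref{l.escape} give
\begin{equation}\label{e.lower}
\sigma(U(z,20\rho))\ge\cp(K)-\cp(A)\ge c\,a\,\Delta(B(z,\rho)\mid A)>0.
\end{equation}
In particular, $\spt\sigma=F$.

\begin{lemma}\label{l.inclusion}
Let $F,F'\in\U(a)$ and $x\in F'$. If $F'\cap U(x,r)\subset F$, then
$F'\cap U(x,r)=F\cap U(x,r)$.
\end{lemma}

\begin{proof}
Suppose that $z\in F\cap U(x,r)\setminus F'$, and define $K$ and $A$ as above. For small $\rho$
the set $F'\cap B(x,|z-x|+\rho)$ is contained in $A$, and it has the same capacity as $K$. This
contradicts \eqref{e.lower}.
\end{proof}

Given a tight measure $\sigma$ for $(F,x)$, let $\pi_{x,r}$ be the probability measure
proportional to $(r^2-|z-x|^2)_+\,d\sigma(z)$, and let $\xi_{x,r}=\int z\,d\pi_{x,r}(z)$ be its
barycenter.

\begin{lemma}\label{l.bary}
If $F\in\U(a)$, then $2(\xi_{x,r}-x)\cdot(y-x)\le|y-x|^2$ for all $y\in F$. If $F\in\U^*(a)$,
then $\xi_{x,r}=x$.
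\end{lemma}

\begin{proof}
Let $x=0$ and $g(t)=(r^2-t)_+^2$. Suppose that $\theta_F(y,s)\le a$ for all $s>0$. Then
$\sigma(B(y,s))\le\sigma(B(0,s))$ for all $s$. Since $g$ is nonincreasing and convex,
\[
0\ge\int\bigl(g(|z-y|^2)-g(|z|^2)\bigr)\,d\sigma(z)
\ge2\int(r^2-|z|^2)_+\,(2z\cdot y-|y|^2)\,d\sigma(z).
\]
Thus $2\xi_{0,r}\cdot y\le|y|^2$. If $F\in\U^*(a)$, we may take $y=\xi_{0,r}$.
\end{proof}

The next result is the capacitary form of Marstrand's theorem.

\begin{theorem}\label{t.marstrand}
Every invariant family $\T\subset\U(a)$ contains a $k$-plane for some $k$. In particular,
$a=\theta_k$ and $k>\alpha$.
\end{theorem}

\begin{proof}
Choose $F\in\T$ whose linear span $V$ has the least dimension, and suppose that there is
$q\in V\setminus F$. Let $x$ be a point of $F$ nearest to $q$, and let $e=x-q$. Any tangent
$F_1$ of $F$ at $x$ belongs to $\T$ and lies in the half-space $H=\{z\in V:z\cdot e\ge0\}$. Fix
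a tight measure $\sigma_1$ for $(F_1,0)$.

We claim that its barycenters $\xi_r=\xi_{0,r}$ are bounded. Otherwise $|\xi_{r_j}|\to\infty$
and $\xi_{r_j}/|\xi_{r_j}|\to\omega$ along some sequence. Lemma \ref{l.bary} then gives
$\omega\cdot y\le0$ for all $y\in F_1$. Integration yields $\omega\cdot\xi_{r_j}\le0$ for all
$j$, which is impossible.

By Lemma \ref{l.tight}, there are $R_j\to\infty$ such that $F_1/R_j\to F_2\in\T$ and the
correspondingly rescaled copies of $\sigma_1$ converge to a tight measure $\sigma_2$ for
$(F_2,0)$. The barycenter of $\sigma_2$ at radius $r$ is $\lim_j\xi_{rR_j}/R_j=0$. Since
$F_2\subset H$, it follows that $z\cdot e=0$ on $\spt\sigma_2=F_2$. This contradicts the choice
of $V$. Hence $F=V$.
\end{proof}

\begin{lemma}\label{l.connected}
If $\alpha<1$, then every $F\in\U(a)$ is connected.
\end{lemma}

\begin{proof}
Suppose that $F$ is the union of disjoint nonempty closed sets $F_1$ and $F_2$. Fix $x\in F_1$,
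let $z$ be a point of $F_2$ nearest to $x$, and set $r=|z-x|$ and $A=F_1\cap B(x,r)$. Fix
$0<\rho<r$ with $A\cap U(z,20\rho)=\emptyset$. For $0<\delta<\rho$ we have
$F\cap B(x,r-\delta)\subset A$. By Lemma \ref{l.key},
\[
a(r+\delta)^\alpha-a(r-\delta)^\alpha\ge\Delta(F\cap B(z,\delta)\mid A)
\ge c\,a\,(\delta/\rho)^\alpha\,\Delta(B(z,\rho)\mid A).
\]
The last increment is positive by Lemma \ref{l.escape}. Letting $\delta\to0$ gives a
contradiction.
\end{proof}

\section{Self-improvement of flatness}\label{s.flat}

In the lemmas of this section $k$ is an integer with $\alpha<k<n$. We first show that a set in
$\U(\theta_k)$ has no holes much larger than the thickness of a slab that contains it.

\begin{lemma}\label{l.holes}
Let $0\in F\in\U(\theta_k)$, and assume that $|z''|\le\eps$ for all $z\in F\cap U(0,16)$. Then
$\dist(y,F)\le C\eps$ for all $y\in\R^k\cap B(0,4)$.
\end{lemma}

\begin{proof}
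Otherwise there are $F_j$, $\eps_j$ and $y_j$ with $\delta_j=\dist(y_j,F_j)>j\eps_j$. Let $x_j$
be a point of $F_j$ nearest to $y_j$. Since $\delta_j\le4$, we have
$U(x_j,2\delta_j)\subset U(0,16)$. Along a subsequence,
$(F_j-x_j)/\delta_j\to F'\in\U(\theta_k)$ and $(y_j-x_j)/\delta_j\to y$. Then
$F'\cap U(0,2)\subset\R^k$, while $y\in\R^k$ and $|y|=\dist(y,F')=1$. This contradicts Lemma
\ref{l.inclusion}.
\end{proof}

The following estimate is the main step. Inside the slab the set may have any fine structure.
Nevertheless, a tight measure gives to every small piece of it a mass of the same order as
$k$-dimensional measure would.

\begin{lemma}\label{l.minor}
For every $0<\delta<1$ there is $\tau>0$ with the following property. Let
$0\in F\in\U(\theta_k)$ and $0<\eps\le\eps_0$, and assume that $|z''|\le\eps$ for all
$z\in F\cap B(0,1)$. Then, for every tight measure for $(F,0)$,
\[
\pi_{0,1}(U(z,\delta\eps))\ge\tau\eps^k\qquad
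\text{whenever }z\in F\text{ and }\tfrac18\le|z|\le\tfrac12.
\]
\end{lemma}

\begin{proof}
Let $\rho=\delta\eps/20$, $s=|z|+\rho$ and $A=F\cap B(0,s)\setminus U(z,20\rho)$. Then
$A\subset A_s$, in the notation of Lemma \ref{l.slab}. Let $\nu=z'/|z'|$ and $w=(s+12\eps)\nu$.
We have $\nu\cdot z\ge|z|-\eps\ge|z|/2$. Moreover, $z+t\nu=w+(0,z'')$ for some
$0<t\le14\eps$. Thus $G=B(z+t\nu,\rho)$ is contained in $B(w,2\eps)$, while $U(w,12\eps)$ does
not meet $A$.

We apply in turn Lemma \ref{l.slab}, Lemma \ref{l.key}, inequality \eqref{e.chain} along the ray
of Lemma \ref{l.escape}, and \eqref{e.lower}. With constants $C_\delta$ that depend also on
$\delta$, we get
\[
c\,\eps^k\le\Delta(B(w,4\eps)\mid A)\le C_\delta\,\Delta(G\mid A)
\le C_\delta\,\Delta(B(z,\rho)\mid A)\le C_\delta\,\sigma(U(z,\delta\eps)).
\]
Finally, $\pi_{0,1}\ge c\,\sigma$ on $U(z,\delta\eps)$.
\end{proof}

We also need the second moments of tight measures on a plane.

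\begin{lemma}\label{l.isotropy}
There is $\lambda>0$ such that every tight measure for $(\R^k,0)$ satisfies
\[
\int z_iz_j\,d\pi_{0,r}(z)=\lambda r^2\delta_{ij},\qquad1\le i,j\le k,\quad r>0.
\]
\end{lemma}

\begin{proof}
Let $D_s=\R^k\cap B(0,s)$, and let $u$ be the capacitary potential of $D_1$. By uniqueness, $u$
is invariant under the group $O(k)$. For a linear map $T$ near the identity, let
$\Phi(T)=\En(u\circ T^{-1})$. This equals
\[
(\det T)^2\iint\frac{|Du|^p}{|T(x-y)|^{n+\beta p}}\,dy\,dx\quad(\beta<1),\qquad
\det T\int|(T^{-1})^{\mathsf t}\nabla u|^p\,dx\quad(\beta=1).
\]
Hence $\Phi$ is smooth, and it is invariant under conjugation by $O(k)$. On symmetric
$k\times k$ matrices, extended by zero to $\R^n$, its derivative at the identity is therefore a
multiple of the trace.

Let $S$ be such a matrix with zero trace, and let $T_t=I+tS$. For all $s>0$,
\[
\sigma(T_tD_s)\le s^\alpha\cp(T_tD_1)\le s^\alpha\Phi(T_t)=(1+O(t^2))\,\sigma(D_s).
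\]
With $g(t)=(r^2-t)_+^2$, this gives
\[
\int g(|T_t^{-1}z|^2)\,d\sigma\le(1+O(t^2))\int g(|z|^2)\,d\sigma.
\]
The derivative of the left-hand side at $t=0$ must vanish, that is,
$\int z\cdot Sz\,d\pi_{0,r}=0$. So the matrix of second moments is scalar. Its trace is
determined by $\sigma(B(0,s))=\theta_ks^\alpha$.
\end{proof}

\begin{lemma}\label{l.improve}
There are $\kappa,\eps_1\in(0,1)$ with the following property. Let $0\in F\in\U^*(\theta_k)$ and
$0<\eps\le\eps_1$. If $F\cap U(0,r)$ lies within distance $\eps r$ of a $k$-dimensional linear
subspace, then $F\cap U(0,\kappa r)$ lies within distance $\frac12\eps\kappa r$ of such a
subspace.
\end{lemma}

\begin{proof}
Let $\kappa$ be a small constant, fixed at the end of the proof, and suppose that no $\eps_1$
works. After scaling and rotating, we obtain $\eps_j\to0$ and sets $0\in F_j\in\U^*(\theta_k)$
such that $|z''|\le\eps_j$ on $F_j\cap U(0,16)$, but $F_j\cap U(0,16\kappa)$ is not within
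distance $\kappa\eps_j/2$ of any $k$-dimensional subspace. Let $h_j(z)=z''/\eps_j$. By Lemma
\ref{l.bary},
\begin{equation}\label{e.mean}
h_j(x)=\int h_j\,d\pi_{x,r},\qquad x\in F_j,\quad r>0,
\end{equation}
where $\pi_{x,r}$ comes from any tight measure for $(F_j,x)$.

\emph{Step 1: decay of oscillation.} Fix $x_0\in\R^k\cap B(0,2)$, and let $\omega_j(r)$ be the
diameter of $h_j(F_j\cap B(x_0,r))$. Fix also $0<\delta<1$ and $0<r\le1$, and let $j$ be large
depending on $r$. By Lemma \ref{l.holes}, there are $N\ge c(r/\eps_j)^k$ points $z_i\in F_j$,
at mutual distances at least $4\eps_j$, with $r/4\le|z_i-x_0|\le3r/8$. The balls
$U_i=U(z_i,2\delta\eps_j)$ are disjoint, and $|h_j-h_j(z_i)|\le2\delta$ in $U_i$.

Let $x\in F_j\cap B(x_0,r/8)$. Lemma \ref{l.minor} applies to $(F_j-x)/r$ with $\eps=2\eps_j/r$.
It gives $\pi_{x,r}(U_i)\ge\tau_1/N$ for all $i$, where $\tau_1\in(0,1)$ depends on $\delta$ but
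not on $r$, $j$, $x$ or $x_0$. Hence
\[
\pi_{x,r}=\tau_1\pi'_x+(1-\tau_1)\pi''_x,
\]
where $\pi'_x$ and $\pi''_x$ are probability measures on $F_j\cap B(x_0,2r)$ and
$\pi'_x(U_i)=1/N$ for every $i$. We compare \eqref{e.mean} at two such points $x$ and obtain
\[
\omega_j(r/8)\le4\delta\tau_1+(1-\tau_1)\,\omega_j(2r).
\]
Since $\omega_j(2)\le2$, iteration gives $\omega_j(2\cdot16^{-l})\le4\delta+2(1-\tau_1)^l$ for
each $l\in\N$ and all large $j$, uniformly in $x_0$.

Here $\delta$ is arbitrary. By Lemma \ref{l.holes} and the Arzel\`a--Ascoli argument, there are
a subsequence and a continuous map $h\colon\R^k\cap B(0,2)\to\R^{n-k}$ such that $|h|\le1$,
$h(0)=0$ and
\begin{equation}\label{e.conv}
\sup\{|h_j(z)-h(z')|:z\in F_j\cap B(0,2)\}\to0.
\end{equation}

\emph{Step 2: the limit is harmonic.} Let $x\in\R^k\cap U(0,1)$, and choose $x_j\in F_j$ with
$x_j\to x$. Fix $0<r<1$. We pass to the limit in \eqref{e.mean} along a subsequence, using
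\eqref{e.conv} and Lemma \ref{l.tight}. This gives $h(x)=\int h\,d\pi_{x,r}$, where $\pi_{x,r}$
comes from a tight measure for $(F,x)$ and $F\in\U^*(\theta_k)$ is a limit of the sets $F_j$. By
Lemma \ref{l.holes}, $F$ agrees with $\R^k$ in $U(0,4)$. The barycenter of $\pi_{x,r}$ is $x$.
The proof of Lemma \ref{l.isotropy} uses the measure only in $B(x,2r)$, and so the covariance of
$\pi_{x,r}$ is $\lambda r^2$ times the identity of $\R^k$.

Let $f$ be a component of $h$, and let $\tilde f$ be the harmonic function in the unit ball of
$\R^k$ with the same boundary values. Suppose that $f-\tilde f+\eta|\cdot|^2$, where $\eta>0$,
has an interior maximum at $x$. Integration against $\pi_{x,r}$ and Taylor's formula for
$\tilde f$ give $0\ge\eta k\lambda r^2+O(r^3)$ as $r\to0$, which is impossible. Letting
$\eta\to0$, we get $f\le\tilde f$. The same argument applies to $-f$. Thus $h$ is harmonic in
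the unit ball.

\emph{Step 3: conclusion.} Let $L$ be the derivative of $h$ at the origin. Then
$|h(x)-Lx|\le C|x|^2$ for $|x|\le1/2$. If $\kappa\le1/32$, then \eqref{e.conv} gives
\[
|z''-\eps_jLz'|\le(C\kappa^2+o(1))\,\eps_j,\qquad z\in F_j\cap U(0,16\kappa).
\]
We fix $\kappa$ so that also $C\kappa\le1/4$. For large $j$, the graph of $\eps_jL$ then
contradicts the choice of $F_j$.
\end{proof}

\begin{theorem}\label{t.stable}
Let $\alpha<k\le n$ and $0\in F\in\U^*(\theta_k)$. There is $\eps_1=\eps_1(n,\beta,p)>0$ such
that if $\fl^k_F(0,r)\le\eps_1$ for all $r\ge1$, then $F$ is a $k$-plane.
\end{theorem}

\begin{proof}
By Lemma \ref{l.inclusion}, it suffices to show that $F$ is contained in a $k$-plane. This is
trivial if $k=n$. Otherwise, let $R\ge1$ and apply Lemma \ref{l.improve} $l$ times, starting from
the radius $\kappa^{-l}R$. We find that $F\cap U(0,R)$ lies within distance $2^{-l}R$ of a
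$k$-dimensional subspace. Now let $l\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Capacities of almost critical order}\label{s.critical}

In this section $d$ is an integer with $\alpha<d<n$, and $\gamma_j\le\beta$ decreases strictly
to $\gamma=(n-d)/p$. We write $\cp_j$ and $\En_j$ for the capacity and the energy with
parameters $(\gamma_j,p)$. Their homogeneity is $\alpha_j=n-\gamma_jp$, which increases to $d$.
Let $a_j$ be the capacity $\cp_j$ of a $d$-dimensional unit disc. The idea of the next lemma is
that $\cp_j$ becomes additive in the limit; compare \cite{CH} for Riesz equilibrium measures.

\begin{lemma}\label{l.critical}
Let $F$ be a closed set with $0\in F$. Assume that $\cp_j(F\cap B(y,r))=a_jr^{\alpha_j}$ for all
$j$, $y\in F$ and $r>0$. Then $F$ is the support of a measure $\mu$ with $\mu(B(y,r))=r^d$ for
all $y\in F$ and $r>0$.
\end{lemma}

\begin{proof}
We have $0<\gamma<1$, and we may assume that $\gamma_j<1$. The disc has zero
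$(\gamma,p)$-capacity, and the energy of a fixed test function is continuous in the order. Hence
$a_j\to0$.

We first show that, for disjoint compact sets $K_1,K_2\subset F\cap B(0,R)$,
\begin{equation}\label{e.add}
\cp_j(K_1)+\cp_j(K_2)\le a_j(R^d+o(1))\qquad\text{as }j\to\infty.
\end{equation}
Let $0\le u_j\le1$ be test functions for $F\cap B(0,R)$ with $\En_j(u_j)=a_j(R^d+o(1))$. Fix
$0<t<1$ and let $w_j=(u_j-t)_+/(1-t)$. The constants in the fractional Sobolev inequality are
locally bounded in the order, and so
\[
\|w_j\|_p^p\le|\{u_j>t\}|=O(a_j^{n/\alpha_j})=o(a_j).
\]
Choose Lipschitz functions $0\le\chi_i\le1$ with disjoint supports and $\chi_i=1$ on $K_i$. We
have $|D(\chi_iw_j)|\le\chi_i(y)|Dw_j|+w_j(x)|D\chi_i|$. By Minkowski's inequality,
\[
\bigl(\En_j(\chi_1w_j)+\En_j(\chi_2w_j)\bigr)^{1/p}\le\En_j(w_j)^{1/p}+O(\|w_j\|_p)
\le\frac{\En_j(u_j)^{1/p}}{1-t}+o(a_j^{1/p}).
\]
Since $t$ is arbitrary, \eqref{e.add} follows.

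Let $\sigma_j$ be tight for $(F,0)$ with respect to $\cp_j$, and let $\mu$ be a weak limit of a
subsequence of $\sigma_j/a_j$. Then $\spt\mu\subset F$, and $\mu(B(y,r))\le r^d$ for $y\in F$.
For the reverse inequality, let $s<r$ and $R>|y|+r$. We apply \eqref{e.add} to
$K_1=F\cap B(y,s)$ and $K_2=F\cap B(0,R)\setminus U(y,r)$, and get
\[
\sigma_j(B(y,r))\ge a_jR^{\alpha_j}-\cp_j(K_2)\ge\cp_j(K_1)-o(a_j)=a_j(s^d-o(1)).
\]
Hence $\mu(B(y,r))\ge s^d$ for all $s<r$.
\end{proof}

We use the following theorem of Preiss \cite{Preiss}, in the form given in
\cite[Theorem 2.4]{Tolsa}. Let $\mu$ be as in Lemma \ref{l.critical}, and consider its tangent
measure at infinity. There is $\tau_0(n,d)>0$ such that if the support of this measure lies, in
the unit ball, within distance $\tau_0$ of a $d$-plane, then $\spt\mu$ is a $d$-plane. The
support of the tangent measure is the limit of $F/r$ as $r\to\infty$. We thus obtain a
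counterpart of Theorem~\ref{t.stable}.

\begin{theorem}\label{t.stable2}
Let $F$ be as in Lemma \ref{l.critical}. If $\fl^d_F(0,r)\le\tau_0$ for all $r\ge1$, then $F$ is
a $d$-plane.
\end{theorem}

\section{Density theorems}\label{s.density}

Let $E$ be closed. A set $G\subset E$ is \emph{porous at} $x\in G$ if
$\limsup_{E\ni y\to x}\dist(y,G)/|y-x|>0$. It is \emph{porous} if it is porous at each of its
points, and a countable union of porous sets is \emph{$\sigma$-porous}. For a doubling measure
with support $E$, no point of a porous set is a density point of its closure. Hence
$\sigma$-porous sets are null.

The next two lemmas are versions for sets of arguments of Preiss \cite{Preiss}. We include their
short proofs.

\begin{lemma}\label{l.invariant}
The family $\Tan(E,x)$ is invariant for all $x$ outside a $\sigma$-porous subset of $E$.
\end{lemma}

\begin{proof}
This family is always nonempty, closed and invariant under dilations. For $W$ in a countable
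base of $\mathcal X$ and $i\in\N$, let
\[
G_{W,i}=\{x\in E:E_{x,r}\notin W\text{ for all }r<1/i\}.
\]
We discard all points at which one of the sets $G_{W,i}$ is porous. They form a $\sigma$-porous
set.

Let $x$ be a remaining point, let $F=\lim_jE_{x,r_j}\in\Tan(E,x)$, and let $y\in F$. If
$F-y\notin\Tan(E,x)$, then $x\in G_{W,i}$ for some $i$ and some $W\ni F-y$. Since $G_{W,i}$ is
not porous at $x$, there are $x_j\in G_{W,i}$ with $(x_j-x)/r_j\to y$. Then
$E_{x_j,r_j}\to F-y\in W$, which is a contradiction.
\end{proof}

\begin{lemma}\label{l.connect}
Let $\eps_*>0$, and assume that $\Tan(E,x)$ contains a $k$-plane. Assume also that every
$F\in\Tan(E,x)$ with $\sup_{r\ge1}\fl_F^k(0,r)\le\eps_*$ is a $k$-plane. Then every tangent of
$E$ at $x$ is a $k$-plane.
\end{lemma}

\begin{proof}
Otherwise there is $0<\eps\le\eps_*/2$ such that $\fl_E^k(x,2^{-i})>\eps$ for infinitely many
$i\in\N$. Since one tangent is a $k$-plane, there are arbitrarily long runs of consecutive $i$
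with $\fl_E^k(x,2^{-i})\le\eps$. Let $i_j$ be the first index after a run of length at least $j$
for which $\fl^k_E(x,2^{-i_j})>\eps$. A limit $F$ of a subsequence of $E_{x,2^{-i_j}}$ satisfies
$\fl_F^k(0,r)\le2\eps$ for all $r\ge1$. Hence it is a $k$-plane, which contradicts the choice of
$i_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.tangents}]
By Lemma \ref{l.invariant}, we may assume that $\T=\Tan(E,x)$ is invariant. Suppose that the
density exists at $x$ and equals $a$. Then $a\ge c_0$. By Lemma \ref{l.cont},
$\theta_F(0,r)=a$ for all $F\in\T$ and $r>0$. Invariance gives
\begin{equation}\label{e.inU}
\Tan(E,x)\subset\U(a),
\end{equation}
and (a) follows from Theorem \ref{t.marstrand}.

If the density exists strongly, then Lemma \ref{l.cont} also gives $\theta_F(y,r)\le a$ whenever
$F\in\T$ and $|y|\le r$. By invariance, this holds for all balls that meet $F$. Thus
$\T\subset\U^*(\theta_k)$, and all tangents are $k$-planes by Theorem \ref{t.stable} and Lemma
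\ref{l.connect}. Conversely, if all tangents are $k$-planes, then both sides of \eqref{e.strong}
equal $\theta_k$, by Lemma \ref{l.cont} and \eqref{e.plane}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The restriction of $\Ha^d$ to $E$ is doubling. The tangents of $E$ are the supports of its
tangent measures, and they are Ahlfors $d$-regular. In particular, a $k$-plane can be a tangent
only if $k=d$. For integer $d$, the set $E$ is $d$-rectifiable if and only if, at almost every
point, all of its tangents are $d$-planes. This is the Marstrand--Mattila criterion
\cite[Theorem 16.2]{MatBook}, specialized to Ahlfors regular sets.

Theorem \ref{t.tangents}(b) now shows that (i) and (ii) are equivalent. Applied with the
parameters $(\gamma_j,p)$, it shows that (i) implies (iii). The claim that $d$ is an integer and
the density equals $\theta_d$ follows from Theorem \ref{t.tangents}(a).

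Assume (iii). Then $d$ is an integer, and we may assume that $d<n$. At almost every point some
tangent is a $d$-plane, and by \eqref{e.inU} all tangents satisfy the assumption of Lemma
\ref{l.critical}. By Theorem \ref{t.stable2} and Lemma \ref{l.connect}, all tangents are
$d$-planes. Thus (i) holds.

Finally, assume that $d=1$ and that the density exists almost everywhere. Then $\alpha<1$. By
\eqref{e.inU} and Lemma \ref{l.connected}, all tangents are connected at almost every point. Bate
and Valentine \cite{BV} proved that a set of finite $\Ha^1$ measure is $1$-rectifiable if, at
almost every point, its lower density is positive and all of its tangents are connected. We
apply this to bounded pieces of $E$. If $n=2$, the only other case is $d=2$, where (i) is
trivial.
\end{proof}

\begin{remark}
The exceptional set in Theorem \ref{t.tangents} may have positive capacity. If $\alpha<n-1$, an
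example is the boundary of a half-space. Also, Ahlfors regularity cannot be replaced by
\eqref{e.cdc} in Theorem~\ref{t.main}. Indeed, if $\alpha<1$, the density exists strongly at
every point of an unrectifiable snowflake curve all of whose tangents are lines.
\end{remark}

\section{Uniform rectifiability}\label{s.ur}

Let $E$ be Ahlfors $d$-regular with $\alpha<d<n$, and let $\mu$ be the restriction of $\Ha^d$ to
$E$. A set $\mathcal B\subset E\times(0,\diam(E))$ is a \emph{Carleson set} if there is
$M<\infty$ such that
\[
\int_0^R\int_{B(x_0,R)}\mathbf 1_{\mathcal B}(x,r)\,d\mu(x)\,\frac{dr}r\le MR^d
\qquad\text{for all }x_0\in E\text{ and }0<R<\diam(E).
\]
For integer $d$, David and Semmes proved that $E$ is uniformly rectifiable if and only if
$\{(x,r):\fl_E^d(x,r)>\eps\}$ is a Carleson set for every $\eps>0$. Moreover, it suffices to
check this for one sufficiently small $\eps=\eps(n,d,C_E)$; see
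\cite[Theorem I.2.4 and Remark II.2.5]{DS}.

\begin{definition}
Let $0<\eta<1$. A pair $(x,r)\in E\times(0,\diam(E))$ is \emph{$\eta$-good} if
\[
\theta_E(y,t)\le\theta_E(z,s)+\eta
\]
for all $y\in B(x,r/\eta)$, $z\in E\cap B(x,r/\eta)$ and $s,t\in[\eta r,r/\eta]$. The set of the
remaining pairs is denoted by $\mathcal B_\eta$.
\end{definition}

The function $\theta_E$ is upper semicontinuous. Hence $\mathcal B_\eta$ is an analytic set, and
in particular it is measurable.

\begin{theorem}\label{t.ur}
Let $E\subset\R^n$ be Ahlfors $d$-regular, where $\alpha<d<n$ is a real number. There is
$\eta_0=\eta_0(n,\beta,p,d,C_E)>0$ such that the following conditions are equivalent:
\begin{itemize}
\item[(i)] $d$ is an integer and $E$ is uniformly rectifiable.
\item[(ii)] $\mathcal B_\eta$ is a Carleson set for every $0<\eta<1$.
\item[(iii)] $\mathcal B_{\eta_0}$ is a Carleson set.
\end{itemize}
\end{theorem}

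\begin{proof}
Assume (i) and fix $\eta$. By Lemma \ref{l.cont}, \eqref{e.plane} and compactness, there is
$\eps>0$ such that $(x,r)$ is $\eta$-good whenever $3r/\eta<\diam(E)$ and
$\fl_E^d(x,3r/\eta)\le\eps$. Hence (ii) follows from the theorem of David and Semmes. Clearly
(ii) implies (iii). It remains to choose $\eta_0$ so that (iii) implies (i).

\emph{Step 1: limits of good pairs.} Let $E_j$ be Ahlfors $d$-regular with constant $C_E$, and
let $(x_j,r_j)$ be $\eta_j$-good for $E_j$, where $\eta_j\to0$. We have
$\theta_{E_j}(x_j,r_j/\eta_j)\ge c_0-\eta_j$, and so $\diam(E_j)/r_j\to\infty$. By Lemma
\ref{l.cont}, a subsequence of $(E_j-x_j)/r_j$ converges to an Ahlfors $d$-regular set
$F\in\U^*(a)$ with $a\ge c_0$. By Theorem \ref{t.tangents}(a), $d$ is an integer, $a=\theta_d$,
and $F$ has a $d$-plane as a tangent at a dense set of points.

If $d$ is not an integer, it follows that there are no $\eta_0$-good pairs when $\eta_0$ is
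small, and then (iii) fails. So let $d$ be an integer and write $\fl=\fl^d_E$. Fix
$\eps\le\eps_1/2$ so small that $8\eps$ is admissible in the criterion of David and Semmes. We
claim that there are integers $N>L\ge2$ and $\eta_0>0$ such that every $\eta_0$-good pair
$(x,r)$ has the following properties.
\begin{itemize}
\item[(A)] If $\fl(x,2^lr)\le\eps$ for $1\le l\le L$, then $\fl(x,r)\le\eps$.
\item[(B)] There are $y_0\in E\cap B(x,r/2)$ and an integer $L<m\le N$ such that
$\fl(y,2^{l-m}r)\le\eps$ for all $y\in E\cap B(y_0,2^{-m}r)$ and $0\le l\le L$.
\end{itemize}

Suppose that (A) fails with $L=j$ and $\eta_0=1/j$ for every $j$. Then the limit $F$ satisfies
$\fl^d_F(0,r)\le2\eps$ for all $r\ge1$. By Theorem \ref{t.stable} it is a $d$-plane, which
contradicts $\fl^d_{E_j}(x_j,r_j)>\eps$. Thus we can fix $L$.

Suppose next that (B) fails with $N=j$ and $\eta_0=1/j$ for every $j$. The limit $F$ has a
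$d$-plane as a tangent at some $y_*$ with $|y_*|<1/4$. We can therefore choose $m>L$ so that
$F_{y_*,2^{-m}}$ is as close to this plane as we wish. For large $j$, property (B) then holds for
$E_j$, with this $m$ and with points $y_0$ whose rescaled images tend to $y_*$. This proves the
claim.

\emph{Step 2: the Carleson estimate.} Assume (iii). Fix $x_0\in E$, $0<R<\diam(E)$ and
$t\in(1/2,1]$, and let $r_i=2^{-i}tR$ for all integers $i$. Say that $y\in E$ is \emph{flat at}
$i$ if $\fl(y,r_{i-l})\le\eps$ for $0\le l\le L$. For $i\ge1$, let $Y_i$ be the set of points
that are flat at $i$ but not at $i-1$. Let $n_t(y)$ be the number of $i\ge0$ with
$(y,r_i)\in\mathcal B_{\eta_0}$. By (A), a point can cease to be flat only at such an index.
Hence
\begin{equation}\label{e.entries}
\sum_{i\ge1}\mathbf 1_{Y_i}(y)\le1+n_t(y).
\end{equation}

For $i\ge0$, let $X_i$ be the set of $x\in E\cap B(x_0,R)$ such that $(x,r_i)$ is
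$\eta_0$-good and $\fl(x,r_i)>8\eps$. Let $x\in X_i$. For $y\in E\cap B(x,r_i)$ we have
$\fl(x,r_i)\le8\,\fl(y,4r_i)$, and so no such $y$ is flat at $i$. On the other hand, by (B), all
points of $E\cap B(y_0,r_{i+m})$ are flat at $i+m$. Each of them thus belongs to one of the sets
$Y_{i+1},\dots,Y_{i+N}$. From now on $C$ may depend also on $d$, $C_E$ and $N$. We have shown
that
\[
r_i^d\le C\sum_{l=1}^N\mu(Y_{i+l}\cap B(x,r_i)),\qquad x\in X_i.
\]
We integrate over $X_i$, use Fubini's theorem, and sum over $i$. By \eqref{e.entries},
\[
\sum_{i\ge0}\mu(X_i)\le C\sum_{i\ge1}\mu(Y_i\cap B(x_0,2R))
\le C\int_{B(x_0,2R)}(1+n_t)\,d\mu.
\]
Finally, we integrate over $t\in(1/2,1]$ with respect to $dt/t$ and use (iii). This shows that
the $\eta_0$-good pairs with $\fl(x,r)>8\eps$ form a Carleson set. The other pairs form a
Carleson set by (iii). Hence $E$ is uniformly rectifiable.
\end{proof}

\end{document}
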